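\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\DSBS}{\mathrm{DSBS}}
\newcommand{\NEXP}{\mathsf{NEXP}}
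\newcommand{\NP}{\mathsf{NP}}
\newcommand{\NIS}{\textnormal{\textsc{Gap-Non-Int-Sim}}}

\title{The Complexity of Non-Interactive Simulation\\ of Joint Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-interactive simulation, two players receive arbitrarily many samples
of a source $\mu(x,y)$ and must produce one sample of a target $\nu(u,v)$
without communicating. Ghazi, Kamath and Sudan proved that the gap version of
this problem is decidable for binary targets, and asked for its computational
complexity.

We show that it is $\NEXP$-hard. This holds when the target is a pair of
correlated fair bits and the source is an explicit table of rational numbers
whose maximal correlation is a fixed constant below $1$. Unconditionally,
then, the best correlation between two extracted bits cannot be computed to
error $\delta$ in time polynomial in the size of the source and
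$\log(1/\delta)$. We give a nearly matching upper bound. For all finite
targets, and sources of maximal correlation bounded away from $1$, the problem
has exponential-time Merlin--Arthur proofs, and so it is $\NEXP$-complete under
the standard derandomization hypothesis. Finally, under a common form of the
Small-Set Expansion Hypothesis, the quadratic approximation given by
Witsenhausen in 1975 is optimal for polynomial-time algorithms, up to a factor
of about $1.18$ in its leading constant.
\end{abstract}

\tableofcontents

\section{Introduction}

Alice and Bob hold the two halves of an unlimited stream of independent samples
from a known distribution $\mu$ on $\cA\times\cB$. Each must output a fair bit,
and they may not talk. How hard is it to compute the largest correlation
$\rho^*(\mu)$ that their bits can have?

If the outputs are to be jointly Gaussian, the question is easy. Witsenhausen
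\cite{Wit75} showed that the answer is then the maximal correlation $\rho(\mu)$.
This is a singular value, so it can be computed to error $\delta$ in time
polynomial in the size of $\mu$ and $\log(1/\delta)$. Taking signs of the
Gaussians, he obtained
\begin{equation}\label{eq:wit}
 \tfrac{2}{\pi}\arcsin\rho(\mu)\ \le\ \rho^*(\mu)\ \le\ \rho(\mu).
\end{equation}
Determining $\rho^*$ is the basic case of \emph{non-interactive simulation}
\cite{KA16}, in which the players must approximate a prescribed joint law $\nu$.
The subject goes back to G\'acs and K\"orner \cite{GK73} and Wyner \cite{Wyn75}.

\paragraph{Motivation.}
A source is a weighted bipartite graph, and $\rho^*$ measures the best bisection
of its tensor powers. Limits over tensor powers are poorly understood
algorithmically. The Shannon capacity of a graph is the best-known example
\cite{AL06}. In information theory one hopes that such a limit has a tractable
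formula in terms of a single copy of the source, as it does for Gaussian outputs.
Hardness of the one-copy problem does not rule this out, because additional
copies give the players strategies that can bypass the hard instance.

\paragraph{The Cost of Estimating Binary Correlations: Previous Work and our Results.}
Ghazi, Kamath and Sudan \cite{GKS16} gave the first algorithm that approximates
$\rho^*$ to any error $\delta$. Its running time is triply exponential in
$1/\delta$. De, Mossel and Neeman \cite{DMN18} extended decidability to all finite
targets, and Ghazi, Kamath and Raghavendra \cite{GKR18} obtained triply
exponential time in that generality. Wang \cite{Wan26} recently showed that
$\poly(1/\delta)$ samples suffice for each fixed source, with an exponent that
depends on the source. Exhaustive search then takes doubly exponential time.

The first open question in \cite{GKS16} asks for the complexity of the problem,
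and in particular whether the hardness of minimum bisection survives tensoring.
We know of no published hardness result for it. The related single-letter problem
of computing Wyner's common information is $\NP$-hard \cite{BV26}. Our main result
is that tensoring makes bisection much harder than $\NP$.

\begin{theorem}[Informal; see Theorem~\ref{thm:hard}]\label{thm:i1}
Given a source $\mu$ and an error $\delta$, with all numbers written in binary,
it is $\NEXP$-hard to compute $\rho^*(\mu)$ to within $\delta$. This holds even
when $\rho(\mu)$ is a fixed constant less than $1$.
\end{theorem}

The source here is a full table of probabilities, with no succinct encoding. By
the time hierarchy theorems, the associated decision problem is not in $\NP$, and
it needs time $2^{L^{\Omega(1)}}$ on inputs of length $L$. So Witsenhausen's exact
Gaussian algorithm has no Boolean analogue, and this conclusion needs no unproved
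assumption. Our second result shows that Theorem~\ref{thm:i1} is essentially tight.

\begin{theorem}[Informal; see Theorem~\ref{thm:upper}]\label{thm:i2}
Let $\alpha$ be the least nonzero probability of $\mu$. Simulation of a
$k\times k$ target to error $O(\delta)$ has Merlin--Arthur proofs that can be
checked in time
\[
 \exp\Big(O\Big(\frac{\log^2(k/\alpha\delta)}{1-\rho(\mu)}\Big)\Big).
\]
\end{theorem}

When $\rho(\mu)$ is bounded away from $1$, the problem therefore lies between
$\NEXP$ and the exponential-time analogue of $\mathsf{MA}$. These classes coincide
under the standard derandomization hypothesis \cite{IW97}. For a fixed source and
target, the deterministic running time falls from $\exp\exp(\poly(1/\delta))$ to
$\exp\exp(O(\log^2(1/\delta)))$.

The instances in Theorem~\ref{thm:i1} have exponentially small $\alpha$ and
$\delta$. At coarser precision, we reduce minimum bisection to the computation of
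$\rho^*$ with only a constant-factor loss in additive error
(Corollary~\ref{cor:bis}). This gives $\NP$-hardness when $1/\alpha$ and $1/\delta$
are polynomial. For constant error we show that \eqref{eq:wit} is nearly the best
efficient estimate.

\begin{theorem}[Informal; see Theorem~\ref{thm:sse}]\label{thm:i3}
Assume the Small-Set Expansion Hypothesis in the form of Hypothesis~\ref{hyp:sse}.
For every small constant $t>0$, it is $\NP$-hard to distinguish
$\rho^*(\mu)\ge1-t$ from $\rho^*(\mu)\le1-0.75\sqrt t$.
\end{theorem}

With $0.91$ in place of $0.75$, the two cases are distinguished in polynomial time
by \eqref{eq:wit}.

\subsection{Proof Overview}

To prove Theorem~\ref{thm:i1}, we must force the optimal strategy to read many
samples and to hold an exponentially long witness in its truth table. We have
little to work with. The samples are identically distributed, the objective only
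rewards agreement, and the only constraint is that the output be balanced.

Each sample of our source consists of two independent parts, a \emph{head} and a
\emph{tail}. The tail is a noisy three-letter symbol. The head is almost always a
noisy fair sign, but occasionally it is one of several \emph{light} letters. A good
balanced strategy must essentially output the sign of one head. When that head
shows a light letter $i$, the strategy is free to output any Boolean function $F_i$
of the remaining data. By choosing the probabilities of pairs of light letters, we
can reward agreement between any two of the functions $F_i$.

Balance is one linear equation in the means of the $F_i$. We give the light letters
geometrically decreasing masses, so that the digits of this equation prescribe many
means at once. This works because a small correction to the mean of a function of
one tail costs more than it can save at later digits. In this way we force some of
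the $F_i$ to be independent bits read from distinct samples.

The remaining $F_i$ are then confined to an error-correcting code on those bits.
Codewords are so far apart that noise almost never turns one into another. Every
subset of the code can therefore be given nearly the same cost, and the strategy
has exponentially many free choices. The last digits of the balance equation count
these choices, and force them to form a clique in an exponentially large graph.

For Theorem~\ref{thm:i2}, we first reduce the number of samples to a polynomial in
all parameters. We then describe the strategy by a polynomial of logarithmic
degree. For Theorem~\ref{thm:i3}, we adapt the reductions of \cite{RS10,RST12} and
prove their soundness for all tensor powers at once.

\subsection{Roadmap of the paper}

Section~\ref{sec:prelim} contains definitions and the formal theorems.
Section~\ref{sec:main} states two technical lemmas and deduces $\NEXP$-hardness
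from them. The lemmas are proved in Sections~\ref{sec:rigid}--\ref{sec:together}.
Sections~\ref{sec:upper} and~\ref{sec:sse} prove the other two theorems and can be
read independently. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

A \emph{source} is a distribution $\mu$ on a finite set $\cA\times\cB$. We assume
that its marginals $\mu_A,\mu_B$ have full support and that $|\cA|,|\cB|\ge2$. Its
least nonzero probability is $\alpha$. Norms and inner products are taken with
respect to the underlying probability measure. \emph{Boolean} means
$\{0,1\}$-valued, and $\Delta_k$ is the probability simplex in $\mathbb R^k$.

The Markov operator of a source is $(Tg)(x)=\E[g(y)\mid x]$. The \emph{maximal
correlation} $\rho(\mu)$ is its norm on functions of mean zero. A function of $n$
independent coordinates has an orthogonal Efron--Stein decomposition
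$g=\sum_{S\subseteq[n]}g_S$, where $g_S$ depends only on the coordinates in $S$
\cite{OD14}. It has \emph{degree} at most $d$ if $g_S=0$ whenever $|S|>d$. The
operator $T^{\otimes n}$ maps $S$-components to $S$-components with norm at most
$\rho(\mu)^{|S|}$. In particular maximal correlation \emph{tensorizes}:
$\rho(\mu^{\otimes n})=\rho(\mu)$.

\subsection{The non-interactive simulation problem}

A \emph{strategy} is a pair $f:\cA^n\to\Delta_k$, $g:\cB^n\to\Delta_k$. Its output
law gives $(u,v)$ the probability $\E[f_u(x)g_v(y)]$, where
$(x,y)\sim\mu^{\otimes n}$. The players can draw private randomness, to any
accuracy, from disjoint sets of extra samples. So every output law is a limit of
output laws of deterministic strategies.

\begin{problem}[\NIS\ \cite{GKS16}]
Given a source $\mu$, a target $\nu$ on $[k]\times[k]$ and $\delta\in(0,1)$, all
rational and written in binary, distinguish the following cases.
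\begin{itemize}
\item[\textnormal{YES:}] Some deterministic strategy has output law within total
variation distance $\delta$ of $\nu$.
\item[\textnormal{NO:}] No deterministic strategy has output law within $8\delta$
of $\nu$.
\end{itemize}
\end{problem}

We write $L$ for the length of the input. The law of two fair signs with
correlation $c$ is $\DSBS(c)$. We let $\rho^*(\mu)$ be the supremum of
$\E[f(x)g(y)]$ over all $n$ and all $f:\cA^n\to[-1,1]$, $g:\cB^n\to[-1,1]$ of mean
zero.

\begin{theorem}[Hardness]\label{thm:hard}
There is a constant $\rho_0<1$ such that \NIS\ is $\NEXP$-hard under
polynomial-time many-one reductions, even when $\nu$ is a $\DSBS$ and $\mu$ is
symmetric with $\rho(\mu)=\rho_0$.
\end{theorem}

If $\rho(\mu)=1$, the players share a nonconstant random variable and can simulate
every target. So the upper bound only concerns $\rho(\mu)<1$.

\begin{theorem}[Upper bound]\label{thm:upper}
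For $\rho=\rho(\mu)<1$, \NIS\ has a Merlin--Arthur protocol with running time
\[
 \poly(L)\cdot\exp\big(O(\log^2(k/\alpha\delta)/(1-\rho))\big),
\]
and a deterministic algorithm that uses this much space. Consequently, if
$\mathsf E$ requires circuits of size $2^{\Omega(n)}$, the promise problem
restricted to $\rho(\mu)\le\rho_0$ is $\NEXP$-complete.
\end{theorem}

In a regular graph, let $\vol(S)$ be the fraction of vertices in $S$. Let $\Phi(S)$
be the probability that a random step from a random vertex of $S$ leaves $S$.

\begin{hypothesis}[Small-Set Expansion]\label{hyp:sse}
For every $\eta>0$ there is $s>0$ such that the following cases are $\NP$-hard to
distinguish for a regular graph: some nonempty $S$ with $\vol(S)\le s$ has
$\Phi(S)\le\eta$; or every nonempty $S$ with $\vol(S)\le s$ has $\Phi(S)\ge1-\eta$.
\end{hypothesis}

The hypothesis is due to Raghavendra and Steurer \cite{RS10}. We use the form in
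which the second case covers all volumes up to $s$, as in \cite{RSc14}. We do not
know that it follows from the form concerning volume exactly $s$. It is used only
in the next theorem.

\begin{theorem}[Constant error]\label{thm:sse}
Assume Hypothesis~\ref{hyp:sse}. For all rational $\rho\in(0,1)$ and $\gamma>0$,
it is $\NP$-hard to distinguish
\[
 \rho^*(\mu)\ge2^\rho-1-\gamma\qquad\text{from}\qquad
 \rho^*(\mu)\le\tfrac2\pi\arcsin\rho+\gamma,
\]
even when $\rho\le\rho(\mu)\le\rho+\gamma$ and $\alpha\ge1/\poly(L)$.
\end{theorem}

Theorem~\ref{thm:i3} follows by taking $\rho=1-t/1.39$, because
$2^{1-x}-1\ge1-(2\ln2)x$ and
$\frac2\pi\arcsin(1-x)\le1-\frac{2\sqrt2}{\pi}\sqrt x$. As $t\to0$, the ratio
between the constant that \eqref{eq:wit} achieves and the constant that
Theorem~\ref{thm:sse} excludes tends to $\sqrt{2\ln2}<1.18$.

\subsection{Reformulation as a bisection problem}

\begin{fact}\label{fact:gap}
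Let $c\in[0,1]$. The instance $(\mu,\DSBS(c),\delta)$ is a YES instance if
$\rho^*(\mu)\ge c$, and a NO instance if $\rho^*(\mu)<c-48\delta$.
\end{fact}

\begin{proof}
For the first claim, scale down a near-optimal pair and round it with private
randomness. For the second, a strategy within $8\delta$ of the target gives
$\pm1$-valued $f,g$ with $|\E f|,|\E g|\le16\delta$ and $\E[fg]\ge c-16\delta$. Each
function can be given mean zero by a change of at most $16\delta$ in $L^1$.
\end{proof}

Call a source \emph{positive} if it is a symmetric positive semidefinite matrix.
Products of positive sources are positive. Writing $T$ for the operator of the
product under discussion, put
\[
 \cE(f)=\ip{f,f-Tf}=\tfrac12\E(f(x)-f(y))^2 .
\]

\begin{fact}\label{fact:bis}
Let $\mu$ be positive. If $f$ is Boolean with mean $1/2$, then
$\rho^*(\mu)\ge1-4\cE(f)$. If $\cE(f)+|\E f-1/2|\ge h$ for all Boolean $f$ on any
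number of samples, then $\rho^*(\mu)\le1-4h$.
\end{fact}

\begin{proof}
For the first claim, both players use $2f-1$. For the second, Boolean $f,g$ satisfy
\[
 \Pr[f(x)\ne g(y)]=\cE(f)+\cE(g)+\ip{f-g,T(f-g)}\ge\cE(f)+\cE(g).
\]
Apply this to deterministic strategies whose means tend to $1/2$ and whose
disagreement probability tends to $(1-\rho^*)/2$.
\end{proof}

\subsection{Heads, tails and hypercontractivity}

Fix a rational $\eps\in(0,1/100]$. Absolute constants, including those hidden by
$O(\cdot)$, do not depend on $\eps$.

\begin{definition}
A \emph{tail} is the source on $\{1,2,4\}$ in which Alice's letter equals $a$ with
probability $a/7$. Bob's letter is a copy of hers with probability $1-\eps$, and an
independent letter with the same law otherwise.

A \emph{head} is a positive source $W$ on an alphabet $\{+,-\}\cup I$, with marginal
$\pi$, such that
\[
 W(+,-)=\frac\eps4,\qquad W(i,\pm)\ge\frac{\pi(i)}4\ \ (i\in I),\qquad
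 \pi(I)\le\frac1{100},\qquad \Big|\pi(+)-\frac12\Big|\le\frac1{100}.
\]
The letters in $I$ are \emph{light}. A \emph{standard space} is a finite product of
heads and tails, which we call its coordinates.
\end{definition}

Light letters may have arbitrarily small mass, so the usual hypercontractive
constants of a standard space are unbounded. We only need hypercontractivity for
the large eigenvalues. In each coordinate fix an orthonormal eigenbasis containing
the constant $1$. Call a nonconstant basis function \emph{slow} if its eigenvalue
is at least $0.9$. Let $V_d$ be the span of all products of at most $d$ slow
functions from distinct coordinates.

\begin{lemma}\label{lem:spec}
On every standard space the following hold.
\begin{enumerate}
\item[(a)] $\cE(F)\ge\eps\Var F$ for all $F$.
\item[(b)] On $V_d^\perp$, the eigenvalues of $T$ are at most
$\max\{0.9,(1-\eps)^{d+1}\}$.
\item[(c)] $\|P\|_4\le C_0\|P\|_2$ for all $P\in V_5$, where $C_0$ is an absolute
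constant.
\end{enumerate}
\end{lemma}

\begin{proof}
A tail has two slow functions. Both have eigenvalue $1-\eps$ and are bounded by
$\sqrt7$. For a function $\psi$ on a head, put $c=(\psi(+)+\psi(-))/2$. Then
\[
 \cE(\psi)\ge\frac\eps4(\psi(+)-\psi(-))^2+\sum_{i\in I}\frac{\pi(i)}2(\psi(i)-c)^2
 \ge\eps\,\E(\psi-c)^2\ge\eps\Var\psi .
\]
So in each coordinate the nonconstant basis functions have eigenvalues in
$[0,1-\eps]$. This proves (a) and (b).

A light letter moves to a sign with probability at least $1/2$. Hence functions
vanishing on both signs have Rayleigh quotient at most $1/2$. By the min-max
principle, a head has at most one slow function $\psi$. Since $\pi(\pm)\ge0.48$, we
have $|\psi(\pm)|\le3/2$. If $\|\psi\|_\infty>3/2$, the eigenvalue equation at a
maximizing letter gives $0.9\|\psi\|_\infty\le\|\psi\|_\infty/2+3/4$. Thus every
slow function is bounded by $3$.

Write $P=\sum_\chi a_\chi\chi$ in the product basis, and let $S(\chi)$ be the set of
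coordinates used by $\chi$. The moment $\E[\chi_1\chi_2\chi_3\chi_4]$ vanishes if
some coordinate is used exactly once. Otherwise it is at most $3^{20}$ in absolute
value. Let $Z_j$ be independent, equal to $2$ with probability $1/5$ and to $-1/2$
otherwise. They have mean $0$, variance $1$, and third and fourth moments at least
$1$. Comparing term by term,
\[
 \E P^4\le3^{20}\,\E\Big(\sum_\chi|a_\chi|\prod_{j\in S(\chi)}Z_j\Big)^4 .
\]
By the hypercontractive inequality for a fixed biased bit \cite{OD14}, multilinear
polynomials of degree $5$ in the $Z_j$ have $4$-norm at most a constant times their
$2$-norm. At most $2^5$ functions $\chi$ share a set $S(\chi)$, so the right side is
$O(\|P\|_2^4)$.
\end{proof}

\section{Main Technical Lemmas and Overview}\label{sec:main}

The reduction passes through an optimization problem over many Boolean functions.

\begin{definition}
A \emph{program} consists of a finite set $I$ and rational numbers $\ell_i>0$,
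$w_{ij}=w_{ji}\ge0$, $c_i$ and $K$, where $i,j\in I$. We require that $w_{ii}=0$, that
$0\le K\le\sum_i\ell_i$, and that $\frac12\operatorname{diag}(\ell)+w$ be positive
semidefinite.

An \emph{assignment} is a family $F=(F_i)_{i\in I}$ of Boolean functions on a common
standard space. Its \emph{energy} and \emph{defect} are
\[
 \cH(F)=\sum_i\ell_i\cE(F_i)-\sum_{i,j}w_{ij}\ip{F_i,TF_j}+\sum_ic_i\E F_i,
 \qquad D(F)=\Big|\sum_i\ell_i\E F_i-K\Big| .
\]
We write $\cH_\lambda=\cH+\lambda D$.
\end{definition}

\begin{lemma}[Embedding]\label{lem:embed}
There is an absolute rational constant $\eta_0>0$ with the following property.
Suppose we are given a program and a rational $\Lambda$ with
$\Lambda\ell_i\ge2(\ell_i+2\sum_jw_{ij}+|c_i|)$ for all $i$. Put
$\tau=\eta_0\eps/(\Lambda^2\sum_i\ell_i)$. In polynomial time we can compute a
positive source $\mu$ with $\rho(\mu)=1-\eps$, and a rational $a\in[1-2\eps,1-\eps]$,
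such that:
\begin{enumerate}
\item[(i)] If an assignment $F$ on a product of tails has $D(F)=0$, then
$\rho^*(\mu)\ge a-4\tau\cH(F)$.
\item[(ii)] If every assignment has $\cH_{2\eps}(F)\ge h$, then
$\rho^*(\mu)\le a-4\tau h$.
\end{enumerate}
\end{lemma}

An instance of \textsc{Succinct-3Sat} is a circuit that maps the index of a clause
to its three literals. Deciding whether the formula so described is satisfiable is
$\NEXP$-complete \cite{PY86}.

\begin{lemma}[Hard programs]\label{lem:program}
If $\eps$ is a sufficiently small absolute constant, there is a polynomial-time map
from instances of \textsc{Succinct-3Sat} to a program and rationals $h_0$ and
$\Gamma>0$ such that:
\begin{enumerate}
\item[(i)] If the formula is satisfiable, some assignment on a product of tails has
$D(F)=0$ and $\cH(F)\le h_0$.
\item[(ii)] Otherwise, every assignment has $\cH_{2\eps}(F)\ge h_0+\Gamma$.
\end{enumerate}
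In both cases $h_0$ is the energy of some assignment.
\end{lemma}

\subsection{Proof overview}

\begin{description}
\item[Step 1:] \emph{Rigidity.} A Boolean function that nearly attains
Lemma~\ref{lem:spec}(a) is close to a function of one coordinate, and small
deviations have a linear cost (Section~\ref{sec:rigid}).
\item[Step 2:] \emph{Embedding.} Applied to a balanced strategy, rigidity proves
Lemma~\ref{lem:embed} (Section~\ref{sec:embed}).
\item[Step 3:] \emph{Counting.} We express satisfiability through containments and
cardinalities of sets of codewords (Section~\ref{sec:count}).
\item[Step 4:] \emph{Layering.} We build a program in four layers of decreasing
weight. Each layer is forced by the ones before it, and the last layer encodes the
counting problem (Section~\ref{sec:together}).
\end{description}

\subsection{Hardness of \texorpdfstring{\NIS}{Gap-Non-Int-Sim}}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
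Apply Lemma~\ref{lem:program} and then Lemma~\ref{lem:embed}, with the least
admissible $\Lambda$. Put $c=a-4\tau h_0$ and $\delta=\tau\Gamma/13$. Every energy is
at most $\Lambda\sum_i\ell_i$ in absolute value, so $|\tau h_0|\le\eta_0\eps$ and
$c\in(0,1)$. A satisfiable formula gives $\rho^*(\mu)\ge c$. An unsatisfiable one
gives $\rho^*(\mu)\le c-52\delta$. Fact~\ref{fact:gap} completes the proof, with
$\rho_0=1-\eps$.
\end{proof}

\section{Rigidity of Dictators}\label{sec:rigid}

Part (a) of the next lemma is the small-set argument of Kahn, Kalai and Linial
\cite{KKL88}. Part (b) is a version of the Friedgut--Kalai--Naor theorem
\cite{FKN02,JOW15}. We include the proofs to show that the constants do not depend
on $\eps$ or on the light letters.

\begin{lemma}\label{lem:fkn}
There are absolute constants $\eta_1,C_1>0$ such that the following hold on every
standard space.
\begin{enumerate}
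\item[(a)] If $e$ takes values in $\{-1,0,1\}$ and $\|e\|_1\le\eta_1$, then
$\cE(e)\ge4\eps\|e\|_1$.
\item[(b)] Let $F$ be Boolean, with $\Var F\ge1/10$ and $\cE(F)\le\eps(\Var F+t)$,
where $t\le1/100$. Then $\|F-J\|_1\le C_1t$ for some Boolean function $J$ of one
coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P$ be the projection of $e$ onto $V_5$. Then
$\|P\|_2^2=\ip{e,P}\le\|e\|_{4/3}\,C_0\|P\|_2$. So
$\|P\|_2^2\le C_0^2\|e\|_1^{3/2}\le\|e\|_1/5$ if $\eta_1$ is small. By
Lemma~\ref{lem:spec}(b), $\cE(e)\ge5\eps\|e-P\|_2^2\ge4\eps\|e\|_1$.

(b) Let $P=\E F+\sum_jP_j$ be the projection of $F$ onto $V_1$, where $P_j$ has mean
zero and depends only on coordinate $j$. Lemma~\ref{lem:spec} gives
$\cE(F)\ge\eps\Var F+\frac\eps2\|F-P\|_2^2$, so $\|F-P\|_2^2\le2t$.

Put $q=\sum_{i\ne j}P_iP_j\in V_2$. The function $P^2-P-q$ is a sum of functions of
single coordinates, so it is orthogonal to $q$. Since $F^2=F$,
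\[
 \|q\|_2^2=\ip{q,(P-F)(P+F-1)}\le C_0\|q\|_2\cdot\sqrt{2t}\cdot(C_0+1).
\]
Thus $\|q\|_2^2=O(t)$. Let $v_j=\|P_j\|_2^2$ and $v=\sum_jv_j\ge0.08$. We have
$\|q\|_2^2=2\sum_{i\ne j}v_iv_j\ge2v(v-\max_jv_j)$. Hence
$\|F-\E F-P_j\|_2^2=O(t)$ for some $j$. Rounding $\E F+P_j$ to the nearest bit gives
$J$.
\end{proof}

For $S\subseteq\{1,2,4\}$, an \emph{$S$-dictator} is a function $\one[x_j\in S]$,
where $j$ is a tail coordinate. We write $m(S)$ for its mean. Distinct sets $S$ have
distinct means.

\begin{corollary}\label{cor:rigid}
There is an absolute rational constant $\eta\in(0,1)$ with the following property.
Let $m=m(S)\in(0,1)$, and let $F$ be a Boolean function on a standard space with
$|\E F-m|\le\eta$ and $\cE(F)\le\eps(m(1-m)+\eta)$. Then some $S$-dictator $J$
satisfies
\[
 \cE(F)\ \ge\ \cE(J)+2\eps\|F-J\|_1\ =\ \eps m(1-m)+2\eps\|F-J\|_1 .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:fkn}(b) with $t=2\eta$. For small $\eta$ we obtain $J$ with
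$\|F-J\|_1\le\eta_1$ and $|\E J-m|<1/20$. A Boolean function of a head has mean
within $1/50$ of $\{0,\frac12,1\}$, while $m$ is at distance at least $1/14$ from
this set. So $J$ is a function of a tail, and its mean identifies it as an
$S$-dictator. Put $e=F-J$. Since $J-TJ=\eps(J-m)$, Lemma~\ref{lem:fkn}(a) gives
\[
 \cE(F)-\cE(J)=2\ip{e,J-TJ}+\cE(e)\ge-2\eps\|e\|_1+4\eps\|e\|_1 .\qedhere
\]
\end{proof}

\section{Embedding a Program in a Source}\label{sec:embed}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
\emph{The source.} We build a head whose light letters are the indices of the
program. Set $\pi(i)=\tau\Lambda\ell_i$ and $\pi(+)=\frac12-\tau\Lambda K$, and give
the remaining mass to $-$. For distinct $i,j\in I$, set
\[
 W(i,i)=\tau\ell_i,\quad W(i,j)=\tau w_{ij},\quad
 W(i,+)=\frac\tau2(\Lambda\ell_i-\ell_i-c_i),\quad W(+,-)=\frac\eps4 .
\]
Symmetry and the row sums $\pi$ determine the other entries. In particular
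\[
 W(i,-)=\frac\tau2\Big(\Lambda\ell_i-\ell_i+c_i-2\sum_jw_{ij}\Big).
\]
The condition on $\Lambda$ gives $W(i,\pm)\ge\pi(i)/4$. Put $s=\pi(I)\le\eta_0\eps$.
Then $|\pi(\pm)-\frac12|\le s$, and $W(+,+),W(-,-)\ge0.45$ if $\eta_0$ is small.

For any vector $\psi$, the semidefiniteness condition in the program gives
\[
 \psi^{\mathsf T}W\psi\ge0.4(\psi_+^2+\psi_-^2)+\frac\tau2\sum_i\ell_i\psi_i^2
 -2\sum_i\pi(i)|\psi_i|(|\psi_+|+|\psi_-|).
\]
This is nonnegative, because
$2\pi(i)|\psi_i\psi_\pm|\le\tau\ell_i(\psi_i^2/4+4\Lambda^2\psi_\pm^2)$ and
$4\tau\Lambda^2\sum_i\ell_i=4\eta_0\eps\le0.4$. So $W$ is a head. Let $\mu$ be the
product of $W$ and a tail. Then $\rho(\mu)=1-\eps$, and every $\mu^{\otimes n}$ is a
standard space.

\smallskip\noindent\emph{Normal strategies.}
Given a Boolean $f$ on $\mu^{\otimes n}$ and a head coordinate, let $F_x$ be the
restriction of $f$ to the letter $x$ in that coordinate. Call $f$ \emph{normal} if
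$F_+=1$ and $F_-=0$. In that case $F=(F_i)_{i\in I}$ is an assignment. Expanding
$\cE(f)=\E f-\sum_{x,y}W(x,y)\ip{F_x,TF_y}$ gives
\begin{equation}\label{eq:normal}
 \cE(f)=e_0+\tau\cH(F),\qquad|\E f-\tfrac12|=\tau\Lambda D(F),
\end{equation}
where $e_0=\pi(+)-W(+,+)\in[\eps/4,\eps/4+s]$. Put $a=1-4e_0$. Every assignment on a
product of tails defines a normal strategy, so Fact~\ref{fact:bis} proves (i).

\smallskip\noindent\emph{General strategies.}
For (ii), it suffices by Fact~\ref{fact:bis} to show that every Boolean $f$ satisfies
\begin{equation}\label{eq:goal}
 \cE(f)+2\eps|\E f-\tfrac12|\ge e_0+\tau h .
\end{equation}
The all-zero assignment shows that $h\le2\eps K$. So the right side is at most
$\eps/4+2s$.

Suppose that $f$ violates \eqref{eq:goal}. Since
$\cE(f)\ge\eps\Var f\ge\eps/4-\eps|\E f-\frac12|$, we get
$|\E f-\frac12|\le2\eta_0$ and $\cE(f)\le\eps(\Var f+3\eta_0)$. By
Lemma~\ref{lem:fkn}(b), $f$ is $O(\eta_0)$-close to a Boolean function of one
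coordinate. That function has mean near $1/2$, so the coordinate is a head and the
function separates the two signs. Replace $f$ by $1-f$ if necessary. Then, for this
head, $e_+=F_+-1$ and $e_-=F_-$ have $L^1$ norm $O(\eta_0)$. We choose $\eta_0$ so
that this is at most $\eta_1$.

Let $f^\circ$ be the normal strategy with the same restrictions to light letters,
and put $d=\|f-f^\circ\|_1=\pi(+)\|e_+\|_1+\pi(-)\|e_-\|_1$. We use the identity
\[
 \cE(f)=\sum_x\pi(x)\cE(F_x)+\sum_{\{x,y\}}W(x,y)\ip{F_x-F_y,T(F_x-F_y)},
\]
where the second sum is over unordered pairs of distinct letters. In passing from
$f^\circ$ to $f$, the first sum grows by at least $4\eps d$, by
Lemma~\ref{lem:fkn}(a). Since $T$ is positive semidefinite,
$\ip{G+e,T(G+e)}\ge\ip{G,TG}-2\|e\|_1$ whenever $|G|\le1$. So the second sum falls by
at most
\[
 2(\eps/4+s)(\|e_+\|_1+\|e_-\|_1)\le2\eps d .
\]
Hence $\cE(f)\ge\cE(f^\circ)+2\eps d$, and $f^\circ$ also violates \eqref{eq:goal}.
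By \eqref{eq:normal} and $\Lambda\ge1$, its assignment has $\cH_{2\eps}(F)<h$. This
is a contradiction.
\end{proof}

\subsection{Bisection survives tensoring}

Let $G$ be a weighted graph, viewed as a symmetric distribution on pairs of vertices
with marginal $\vol$. Let $\operatorname{cut}(S)$ be the probability that exactly one
endpoint lies in $S$. Define
\[
 \operatorname{bis}(G)=\min_{\vol(S)=1/2}\operatorname{cut}(S),\qquad
 \operatorname{bis}'(G)=\min_S\big(\operatorname{cut}(S)+2|\vol(S)-\tfrac12|\big).
\]
These agree for regular graphs of even order, since moving vertices of volume $x$
changes the cut by at most $2x$.

\begin{corollary}\label{cor:bis}
There is an absolute constant $c>0$ such that, given $G$, we can compute in
polynomial time a source $\mu$ and a number $a$ with
\[
 a-c\operatorname{bis}(G)\ \le\ \rho^*(\mu)\ \le\ a-c\operatorname{bis}'(G).
\]
If $G$ is unweighted, the probabilities of $\mu$ have a common denominator that is
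polynomial in the size of $G$.
\end{corollary}

\begin{proof}
Take $\eps=1/100$, $\ell_i=\vol(i)$, $K=1/2$, and
\[
 \cH(F)=\sum_i\ell_i\cE(F_i)+\frac\eps8\sum_{i\ne j}G(i,j)
 \big(\E F_i+\E F_j-2\ip{F_i,TF_j}\big).
\]
Here $\sum_jw_{ij}=c_i\le\eps\ell_i/4$. So this is a program, and $\Lambda=4$ is
admissible. A bisection gives a constant assignment of defect zero, whose energy is
$\eps/8$ times its cut.

Conversely, let $d_i$ be the $L^1$ distance from $F_i$ to the nearest Boolean
constant. Then $\cE(F_i)\ge\eps d_i/2$. Rounding each $F_i$ to that constant changes
each of the edge term and $\frac\eps4D$ by at most $\frac\eps4\sum_i\ell_id_i$.
Therefore $\cH_{2\eps}(F)\ge\cH_{\eps/4}(F)\ge\frac\eps8\operatorname{bis}'(G)$. Now
apply Lemma~\ref{lem:embed}.
\end{proof}

Minimum bisection is $\NP$-hard on regular graphs \cite{BCLS87}. So \NIS\ with a
$\DSBS$ target is $\NP$-hard even when $1/\alpha$ and $1/\delta$ are polynomial.
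Any constant additive gap for bisection also transfers. This includes the gap that
\cite{RST12} derives from the exact-volume form of the Small-Set Expansion
Hypothesis.

\section{From Satisfiability to Counting Codewords}\label{sec:count}

Fix an instance of \textsc{Succinct-3Sat} with $N$ clauses, one for each input of
the circuit. A \emph{penalty} on $O(r)$ bits is a function with nonnegative integer
values that is given as a sum of $O(r)$ functions of two bits, each bounded by
$O(1)$.

\begin{lemma}\label{lem:code}
There is an absolute constant $c_0>0$ such that we can compute in polynomial time an
even $r\ge2/c_0$ and a penalty $Q$ on $\{0,1\}^r$ whose zero set $\cC$ has the
following properties.
\begin{enumerate}
\item[(a)] $\cC$ has one word for each clause, and the three literals of the clause
appear at fixed positions of the word.
\item[(b)] Every word has weight $r/2$, and distinct words differ in at least $c_0r$
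positions.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the circuit so that it also encodes its input in an explicit binary code of
constant relative distance \cite{Jus72}. Write the circuit with AND and NOT gates.
For each input, list the values of all wires. Append copies of the encoded input
until they make up at least half of the list and the list is long enough. Finally
append the complement of the entire list. This gives (a) and (b).

Each position other than the inputs is a copy, a negation or a conjunction of
earlier positions. Let $Q$ be the sum of the corresponding terms $(x-z)^2$,
$(x+z-1)^2$ and $xy-2xz-2yz+3z$. These are nonnegative on bits, and vanish exactly
when $z=x$, $z=1-x$ and $z=xy$ respectively.
\end{proof}

Say that $(u,a),(v,b)\in\cC\times[3]$ \emph{conflict} if $u=v$ and $a\ne b$, or if
literal $a$ of $u$ is the negation of literal $b$ of $v$. As in Karp's reduction to
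\textsc{Clique} \cite{Kar72}, the formula is satisfiable exactly when there is a
conflict-free set of size $N$.

For fixed $a,b$, consider the pairs $(u,v)\in\cC^2$ for which $(u,a)$ and $(v,b)$ do
not conflict. Partition them into $O(r^2)$ \emph{classes}, as follows. Record the
first position at which literal $a$ of $u$ differs from the negation of literal $b$
of $v$. If $a\ne b$, also record the first position at which $u$ differs from $v$.

We now define $O(r^2)$ \emph{witness indices}. Each has a \emph{rank}, a
\emph{domain} in $\{0,1\}^r\times\{0,1\}^r$ that is partitioned into \emph{cells},
and possibly two \emph{parents}.

\begin{center}
\begin{tabular}{l|c|l|l|l}
index & rank & domain & cells & parents\\\hline
$\mathrm{left}_a$, $a\in[3]$ & 0 & $\cC\times\{0,1\}^r$ & $\{u\}\times\{0,1\}^r$ & none\\
$\mathrm{right}_b$, $b\in[3]$ & 1 & $\{0,1\}^r\times\cC$ & $\{0,1\}^r\times\{v\}$ & none\\
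$\mathrm{diag}_a$, $a\in[3]$ & 2 & $\{(u,u):u\in\cC\}$ & points & $\mathrm{left}_a,\mathrm{right}_a$\\
a class for $(a,b)$ & 3 & that class & points & $\mathrm{left}_a,\mathrm{right}_b$
\end{tabular}
\end{center}

The domain of each index $i$ is the zero set of a penalty $Q_i$. It is built from
$Q(u)$, $Q(v)$, and tests of equality or inequality between two bits.

A \emph{selection} chooses a union of cells $G_i$ for each witness index. It is
\emph{valid} if $G_i\subseteq G_j$ whenever $j$ is a parent of $i$, and the total
numbers of cells chosen at ranks $0,1,2,3$ are $N,N,N,N^2$. The next lemma is the
familiar way of expressing a clique through counts and precedence constraints, as for
partially ordered knapsack \cite{GJ79}.

\begin{lemma}\label{lem:select}
The formula is satisfiable if and only if there is a valid selection.
\end{lemma}

\begin{proof}
The choices at ranks $0$ and $1$ are sets $X,Y\subseteq\cC\times[3]$. Subject to the
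containments, the largest possible count at rank $2$ is $|X\cap Y|$. The largest
possible count at rank $3$ is the number of non-conflicting pairs in $X\times Y$.
When $|X|=|Y|=N$, these reach $N$ and $N^2$ exactly when $X=Y$ and $X$ is
conflict-free.
\end{proof}

\section{Putting it all together}\label{sec:together}

We now prove Lemma~\ref{lem:program}.

\subsection{The program}

We list the terms of the energy in four layers. Put $\theta=\eta\eps/3$, with $\eta$
from Corollary~\ref{cor:rigid}, and put $M=8r$. The other scales are
\[
 \beta=2^{-Cr}\theta^{M+1},\qquad\gamma=2^{-Cr}\beta,\qquad\zeta=2^{-Cr}\gamma,
\]
where $C$ is a large absolute integer. The index set $I$ will have size $O(r^2)$.

\paragraph{Layer 1: selectors.}
There is an index $(t,S)$ for each $t\in[2r]$ and each $S$ in the list
\begin{equation}\label{eq:chain}
 \{1\},\quad\{1,2\},\quad\{2\},\quad\{2,4\}.
\end{equation}
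Number these indices $i=1,\dots,M$, and put $m_i=m(S)$. Index $i$ has
$\ell_i=\theta^i$ and contributes $\theta^i\cE(F_i)$.

\paragraph{Layer 2: alignment.}
Add the term $-\beta\ip{F_i,TF_j}$ for each pair $i=(t,S)$, $j=(t,S')$ with $S,S'$
consecutive in \eqref{eq:chain}. Add it also for each pair $i=(t,\{1\})$,
$j=(t',\{2\})$ with $t\ne t'$.

The selectors are \emph{aligned} if there are distinct tail coordinates
$x_1,\dots,x_{2r}$ such that $F_{(t,S)}$ equals $J_{(t,S)}=\one[x_t\in S]$ for all
$(t,S)$. In that case put $z_t=\one[x_t=1]$. The selectors $(t,\{1\})$ and
$(t,\{2,4\})$ then compute $z_t$ and $1-z_t$, and we call them the two \emph{readers}
of $t$. We regard cells, domains and penalties as sets and functions of
$z\in\{0,1\}^{2r}$.

\paragraph{Layer 3: gates.}
For each pair $i',i''$ of readers of two different positions there is an index $i$,
with $\ell_i=\gamma$ and term
\[
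 \gamma\Big(\cE(F_i)+\ip{F_i,\tfrac32-TF_{i'}-TF_{i''}}\Big).
\]
Its intended value is $J_i=J_{i'}J_{i''}$, which has mean $m_i=m_{i'}m_{i''}$.

The operator $T$ acts invertibly on functions of two bits $z_t,z_{t'}$, and its
inverse has norm at most $2$ in $L^\infty$. Every function of these two bits is its
maximum minus a nonnegative combination of the four corresponding gates. Apply this to
$T^{-1}$ of each summand of the penalty $Q_i$. We obtain rationals $q_i$ and
$q_{ij}\ge0$ with
\[
 Q_i=q_i-\sum_{\text{gates }j}q_{ij}\,TJ_j,\qquad|q_i|+\sum_jq_{ij}=O(r).
\]
For an arbitrary assignment, put $\widetilde Q_i=q_i-\sum_jq_{ij}TF_j$.

\paragraph{Layer 4: the witness.}
All codewords have the same weight. So each has the same probability $p$, and the
same probability $\sigma$ of being unchanged by the noise, where
\[
 p=(6/49)^{r/2},\qquad\sigma=\big((1-6\eps/7)(1-\eps/7)\big)^{r/2}.
\]
Let $(p_i,\sigma_i)$ be $(p,\sigma)$ at ranks $0,1$ and $(p^2,\sigma^2)$ at ranks
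$2,3$. These are the measure of a cell of $i$ and the probability of remaining in it.
Put
\[
 B=|I|N^2+1,\qquad\ell_i=\zeta B^{\operatorname{rank}(i)}/p_i,\qquad
 \kappa=\eps\sigma^2/4,\qquad\omega=\kappa\zeta/(2|I|).
\]
The witness index $i$ contributes
\begin{equation}\label{eq:witness}
 \ell_i\Big(\cE(F_i)-(1-\sigma_i)\E F_i+3\ip{F_i,\widetilde Q_i}\Big)
 +\omega\sum_{j\text{ parent of }i}\big(\sigma\E F_i-\ip{F_i,TF_j}\big).
\end{equation}

Finally, set
\[
 K=\sum_{\text{selectors and gates}}\ell_im_i+\zeta\,(N+NB+NB^2+N^2B^3),
 \qquad\Gamma=\omega\sigma p^2/2 .
\]
Let $h_0$ be the energy of the assignment with aligned selectors, intended gates, and
all witness functions zero. Each nonzero term involves at most two tails, so $h_0$ is
computable in polynomial time. All the numbers above have polynomially many bits.

\paragraph{Separation of the layers.}
The \emph{weight} of a layer is the sum of the absolute values of the coefficients
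$\ell_i,w_{ij},c_i$ that it introduces. Since $Np\le1$, each layer's share of $K$ is
at most the sum of its $\ell_i$. So $0\le K\le\sum_i\ell_i$, and the weight of a layer
bounds its effect on both $\cH$ and $D$.

The quantities $|I|$, $N$, $B$, $1/p$ and $1/\sigma$ are all at most $2^{O(r)}$. For
large $C$ it follows that
\begin{equation}\label{eq:weights}
 \text{layers $2,3,4$ have weights at most }\ \frac{\theta^{M+1}}{1000},\quad
 \frac\beta{1000},\quad\frac\gamma{1000}\ \text{ respectively.}
\end{equation}
We also have $w_{ij}\le\sqrt{\ell_i\ell_j}/(2|I|)$ for all $i,j$. Indeed, between two
selectors $w_{ij}\le\beta$, and between two witness indices $w_{ij}\le\omega$. In the
remaining cases, with $i$ in the later layer, $w_{ij}=O(r)\ell_i$ and
$\ell_i/\ell_j\le2^{O(r)-Cr}$. So $\frac12\operatorname{diag}(\ell)+w$ is diagonally
dominant after rescaling, and we have defined a program.

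\subsection{Completeness}

Suppose that the formula is satisfiable. On a product of $2r$ tails, take aligned
selectors, the intended gates, and the indicators of a valid selection $(G_i)$. A cell
of index $i$ contributes $\zeta B^{\operatorname{rank}(i)}$ to $\sum_i\ell_i\E F_i$, so
$D=0$.

On $G_i$ we have $\widetilde Q_i=Q_i=0$ and $TG_i\ge\sigma_i$. We also have
$TG_j\ge\sigma$ there for each parent $j$. Since
$\cE(G_i)-(1-\sigma_i)\E G_i=\ip{G_i,\sigma_i-TG_i}$, each expression
\eqref{eq:witness} is at most zero. Hence $\cH\le h_0$.

\subsection{Soundness}

Let $F$ be an assignment with $\cH_{2\eps}(F)<h_0+\Gamma$. We round it one layer at a
time and obtain a valid selection.

\paragraph{The selectors become dictators.}
For $i\le M$, put $X_i=\cE(F_i)-\eps m_i(1-m_i)$ and $Y_i=\E F_i-m_i$. By
\eqref{eq:weights} and $\Gamma\le\zeta$,
\[
 \sum_{i\le M}\theta^iX_i+2\eps\Big|\sum_{i\le M}\theta^iY_i\Big|\le\theta^{M+1}.
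\]
Since $|X_i|,|Y_i|\le1$, it follows that for every $n\le M$,
\begin{equation}\label{eq:digits}
 \sum_{i\le n}\theta^iX_i+2\eps\Big|\sum_{i\le n}\theta^iY_i\Big|\le3\theta^{n+1}.
\end{equation}
We claim that for each $i$ there is a tail dictator $J_i$ of mean $m_i$ with
$X_i\ge2\eps d_i$, where $d_i=\|F_i-J_i\|_1$.

Suppose this holds for all $i<n$. Then $X_i\ge2\eps|Y_i|$ for those $i$. By
\eqref{eq:digits} and the triangle inequality,
\[
 X_n+2\eps|Y_n|\le3\theta=\eta\eps .
\]
Lemma~\ref{lem:spec}(a) gives $X_n\ge-\eps|Y_n|$. Hence $|Y_n|\le\eta$ and
$X_n\le\eta\eps$, and Corollary~\ref{cor:rigid} proves the claim for $n$.

Now replace each $F_i$ by $J_i$. This lowers layer 1 by at least $2\eps\theta^id_i$.
It raises the other layers by at most $\theta^{M+1}d_i\le\eps\theta^id_i$, and it
raises $\eps D$ by at most $\eps\theta^id_i$. So the new assignment satisfies
\begin{equation}\label{eq:low}
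 \cH_\eps(F)<h_0+\Gamma .
\end{equation}

\paragraph{The dictators are aligned.}
Let $J$ be an $S$-dictator and $J'$ an $S'$-dictator. If they use different tails,
then $\ip{J,TJ'}=m(S)m(S')$. If they use the same tail, this value changes by
\[
 (1-\eps)\big(m(S\cap S')-m(S)m(S')\big).
\]
The second factor equals $4/49$, $8/49$ and $2/49$ for the consecutive pairs in
\eqref{eq:chain}, and equals $-2/49$ for the pair $\{1\},\{2\}$. So aligned selectors
minimize every term of layer 2, and any other choice of dictators loses at least
$\beta/50$. By \eqref{eq:weights}, such a loss would contradict \eqref{eq:low}.

\paragraph{The gates become correct.}
Let $i$ be a gate, and put $d=\|F_i-J_i\|_1$. The function $\frac32-TJ_{i'}-TJ_{i''}$
is at most $-\frac12+2\eps$ where $J_i=1$, and at least $\frac12-2\eps$ elsewhere.
Also $|J_i-TJ_i|\le2\eps$, so $\cE(F_i)\ge\cE(J_i)-4\eps d$. Replacing $F_i$ by $J_i$
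therefore lowers layer 3 by at least $\gamma(\frac12-6\eps)d$. It raises layer 4 by at
most $\gamma d/1000$, and $\eps D$ by at most $\eps\gamma d$.

Thus we may assume that all gates are correct and that \eqref{eq:low} still holds. Now
$\widetilde Q_i=Q_i$, the difference $\cH-h_0$ is the sum of the expressions
\eqref{eq:witness}, and only witness indices contribute to $D$.

\paragraph{The witness functions become unions of cells.}
Put $\xi=2^{2r}\eps^{c_0r}$. From any starting point, the noise changes at least $c_0r$
bits of $z$ with probability at most $\xi$. In particular, $\xi$ bounds the
probability of moving from one cell of an index to a different cell of that index.

\begin{claim}\label{clm:cells}
For each witness index $i$ and each Boolean function $f$, there is a union $G$ of cells
of $i$ with
\[
 \cE(f)-(1-\sigma_i)\E f+3\ip{f,Q_i}\ \ge\ \kappa\|f-G\|_1-\xi .
\]
\end{claim}

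\begin{proof}
Write $f=f_{\rm out}+\sum_Uf_U$, where $f_U=f\one_U$ for each cell $U$ and
$f_{\rm out}$ is supported outside the domain. Then $\ip{f,Q_i}\ge\E f_{\rm out}$, and
\[
 \ip{f,Tf}\le2\E f_{\rm out}+\sum_U\ip{f_U,Tf_U}+\xi .
\]
So the left side of the claim is at least
\[
 \E f_{\rm out}+\sum_U\big(\sigma_i\|f_U\|_2^2-\ip{f_U,Tf_U}\big)-\xi .
\]
Each cell $U$ is a product set, so the operator $\one_UT\one_U$ is a tensor product
over the coordinates. A coordinate constrained by $z_t=1$ contributes the scalar
$1-6\eps/7$. One constrained by $z_t=0$ contributes the eigenvalues $1-\eps/7$ and
$1-\eps$. Every other coordinate contributes the eigenvalue $1$ and eigenvalues in
$[0,1-\eps]$. Hence $\one_U$ is an eigenfunction with eigenvalue $\sigma_i$, and all
the other eigenvalues are at most $\sigma_i(1-\eps/2)$.

If $f$ has density $y$ in $U$, the summand for $U$ is therefore at least
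\[
 \tfrac12\eps\sigma_i\,p_i\,y(1-y)\ge\kappa\,p_i\min\{y,1-y\}.
\]
Let $G$ be the union of the cells with $y>1/2$.
\end{proof}

Apply the claim to each witness function $F_i$. This gives a selection $G=(G_i)$. Put
$d_i=\|F_i-G_i\|_1$. Replacing $F$ by $G$ changes the parent terms by at most
$\omega|I|\sum_id_i\le\frac\kappa2\sum_i\ell_id_i$. It changes $\frac\kappa2D$ by at
most $\frac\kappa2\sum_i\ell_id_i$. The term $\kappa\sum_i\ell_id_i$ supplied by the
claim pays for both.

If $j$ is a parent of $i$, then $TG_j\le\sigma G_j+\xi$ on $G_i$. Since
$\eps\ge\kappa/2$, we conclude that
\begin{equation}\label{eq:final}
 \cH_\eps(F)-h_0\ \ge\ \omega\sigma\sum_i\sum_{j\text{ parent of }i}\Pr[G_i\setminus G_j]
 +\frac\kappa2D(G)-\xi\Big(\sum_i\ell_i+2|I|\omega\Big),
\end{equation}
where $i$ ranges over the witness indices.

The last term is at most $\zeta\,2^{O(r)}\eps^{c_0r}$, while
$\Gamma\ge\zeta\eps\,2^{-O(r)}$. The hidden constants do not depend on $\eps$, and
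$\eps^{c_0r-1}\le(\eps^{c_0/2})^r$. So for a sufficiently small absolute constant
$\eps$, the last term is at most $\Gamma$. We fix such an $\eps$.

Suppose that the selection is not valid. If a containment fails, the first term of
\eqref{eq:final} is at least $\omega\sigma p^2=2\Gamma$. If a count is wrong, then
$D(G)\ge\zeta$, because the four counts are less than $B$ and base-$B$ expansions are
unique. The second term is then at least $\kappa\zeta/2\ge2\Gamma$. Either case
contradicts \eqref{eq:low}. So the selection is valid, and the formula is satisfiable
by Lemma~\ref{lem:select}. This proves Lemma~\ref{lem:program}. \qed

\section{A Nearly Matching Upper Bound}\label{sec:upper}

Let $\rho=\rho(\mu)<1$. The bipartite graph of $\mu$ is then connected and has
conductance at least $\alpha$. Cheeger's inequality gives $1-\rho\ge\alpha^2/2$.

\subsection{Reducing the number of samples}

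Since the source is part of the input, we need a sample bound whose exponent does not
depend on it. The bound of \cite{Wan26} does not provide this, so we give a direct
proof. Like the Gaussian dimension reduction of \cite{GKR18}, it composes the strategy
with a random map and bounds a mean and a variance.

\begin{lemma}\label{lem:samples}
The output law of any strategy is within $\delta$ of the output law of a strategy on
$n_0=\poly(k/\alpha\delta)$ samples.
\end{lemma}

\begin{proof}
Let $(f,g)$ use $n$ samples and have output law $\nu$. Put
$t=(\delta\alpha(1-\rho)/20k^2)^2$ and $n_0=\lceil t^{-3}\alpha^{-4}\rceil$.

Each map $\phi:[n]\to[n_0]$ defines a strategy on $n_0$ samples $z=(x,y)$. Alice
computes the empirical distribution $\hat x$ of her letters, and puts
$r_x=(\mu_A-(1-t)\hat x)/t$. If this vector has a negative entry, she uses $r_x=\mu_A$
instead. Independently for each $i\in[n]$, she sets $X_i=x_{\phi(i)}$ with probability
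$1-t$, and otherwise draws $X_i$ from $r_x$. She then applies $f$ to $X$. Bob acts in
the same way.

Fix an output pair $(u,v)$, and let $\Psi(\phi,z)$ be its probability given $\phi$ and
$z$. Let $\phi$ be uniformly random and let $z'$ be an independent copy of $z$. Then
\begin{equation}\label{eq:second}
 \E_\phi\big(\E_z\Psi(\phi,z)-\nu(u,v)\big)^2
 =\E_{z,z'}\E_\phi\big[(\Psi(\phi,z)-\nu(u,v))(\Psi(\phi,z')-\nu(u,v))\big].
\end{equation}
Let $\lambda$ be the empirical distribution of the pairs $(z_j,z'_j)$. Call $(z,z')$
\emph{good} if $\lambda$ is pointwise within a factor $1\pm t$ of $\mu\otimes\mu$. By
Chebyshev's inequality, this fails with probability at most $1/(t^2\alpha^4n_0)\le t$.
Fix a good pair.

\emph{The mean.} Over $\phi$ and the private coins, the pairs $(X_i,Y_i)$ are i.i.d.
Their law $\mu'$ has exactly the marginals of $\mu$, and $\sum|\mu'-\mu|\le5t$. So the
Markov operators of $\mu$ and $\mu'$ act between the same spaces, and they differ in
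norm by at most $t'=5t/\alpha\le(1-\rho)/2$. On an Efron--Stein component of size $d$,
their tensor powers differ by at most $dt'(\rho+t')^{d-1}\le2t'/(1-\rho)$. Therefore
\[
 |\E_\phi\Psi(\phi,z)-\nu(u,v)|\le\frac{10t}{\alpha(1-\rho)},
\]
and the same holds for $z'$.

\emph{The covariance.} The pairs $(z_{\phi(i)},z'_{\phi(i)})$ are i.i.d.\ with law
$\lambda$. This law is within a factor $1\pm4t$ of the product of its marginals, so
$\rho(\lambda)\le4t$. The quantities $\Psi(\phi,z)$ and $\Psi(\phi,z')$ are
$[0,1]$-valued functions of $z\circ\phi$ and $z'\circ\phi$ respectively. By
tensorization, their covariance is at most $t$.

So \eqref{eq:second} is at most $2t+(10t/\alpha(1-\rho))^2\le\delta^2/k^4$. Summing over
$(u,v)$, the expected total variation error is at most $\delta$, and some $\phi$
attains this bound.
\end{proof}

\subsection{Short descriptions of strategies}

A table on $n_0$ samples is still doubly exponential in $L$. De, Mossel and Neeman
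\cite{DMN18} used boosting to replace a strategy by the projection of a low-degree
polynomial onto the simplex. We obtain the same form by regularization. Let $\Pi$ be
the orthogonal projection onto degree at most $d$, and let
$\operatorname{Proj}:\mathbb R^k\to\Delta_k$ be the nearest-point map.

\begin{lemma}\label{lem:succinct}
For every $f:\cA^n\to\Delta_k$ and $\lambda>0$, there is $P:\cA^n\to\mathbb R^k$ of
degree at most $d$ with $\|P\|_2\le\lambda^{-1/2}$ and
$\|\Pi(f-\operatorname{Proj}\circ P)\|_2\le\lambda^{1/2}$.
\end{lemma}

\begin{proof}
Let $f':\cA^n\to\Delta_k$ minimize $\|\Pi(f-f')\|_2^2+\lambda\|f'\|_2^2$. Comparison
with $f$ shows that $\|\Pi(f-f')\|_2^2\le\lambda$. Put $P=\Pi(f-f')/\lambda$. The
gradient of the objective at $f'$ is $2\lambda(f'-P)$. So
$\ip{f'(x)-P(x),y-f'(x)}\ge0$ for all $x$ and all $y\in\Delta_k$. This says that
$f'(x)=\operatorname{Proj}(P(x))$.
\end{proof}

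\begin{proof}[Proof of Theorem~\ref{thm:upper}]
In the YES case, Lemma~\ref{lem:samples} gives a strategy on $n_0$ samples that is
within $2\delta$ of $\nu$. Apply Lemma~\ref{lem:succinct} to both players, with
$\sqrt\lambda=\delta/2k^2$ and $d=\lceil\ln(2k^2/\delta)/(1-\rho)\rceil$. Each
replacement changes each output probability by at most
$\sqrt\lambda+\rho^{d+1}\le\delta/k^2$. So the new strategy is within $3\delta$ of $\nu$.

Merlin sends the tables of the Efron--Stein components of the two polynomials. There
are at most $2k(1+n_0/\alpha)^d$ entries, each bounded by $\lambda^{-1/2}\alpha^{-d/2}$.
Since $\operatorname{Proj}$ is $1$-Lipschitz, he can round each entry to
$O(d\log(k/\alpha\delta))$ bits at a further cost of $\delta$. His message has length
$\exp(O(d\log(k/\alpha\delta)))$.

Arthur runs the strategy $\poly(k/\delta)$ times and so estimates its output law to
within $\delta$. He accepts if the estimate is within $6\delta$ of $\nu$. In the YES
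case he accepts with high probability. In the NO case, every message describes a
strategy at distance at least $8\delta$ from $\nu$, so he rejects with high probability.
To set the parameters he only needs $1-\rho$ up to a factor of $2$, which he can compute
in polynomial time.

Enumerating messages and coins gives the space bound. For $\rho\le\rho_0$ the time is
$2^{\poly(L)}$. Under the stated circuit hypothesis, the generator of \cite{IW97}
removes Arthur's coins with polynomial overhead. The problem is then in $\NEXP$, and it
is complete by Theorem~\ref{thm:hard}.
\end{proof}

\section{Optimality of Witsenhausen's Approximation}\label{sec:sse}

We prove Theorem~\ref{thm:sse}. Unordered noisy tuples of vertices were used in
\cite{RS10}, and the erasure of most entries in \cite{RST12}. What we need beyond those
works is a soundness bound that is independent of the number of samples.

We use the following form of the Majority is Stablest theorem \cite{MOO10}. For a
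function on a product space, put
$\operatorname{Inf}_j^{\le d}(f)=\sum_{S\ni j,\,|S|\le d}\|f_S\|_2^2$.

\begin{theorem}[\cite{DMR09,Mos10}]\label{thm:mis}
Fix $\rho\in(0,1)$, $\gamma'>0$ and an integer $1/\beta\ge2$. Let $z$ consist of
independent bits of mean $\beta$. Obtain $z'$ by keeping each bit with probability $\rho$
and resampling it otherwise. There are $d$ and $\tau>0$, independent of the number of
bits, such that the following holds. If $f,g$ take values in $[-1,1]$ and
$\min\{\operatorname{Inf}^{\le d}_j(f),\operatorname{Inf}^{\le d}_j(g)\}<\tau$ for every
$j$, then
\[
 \E[f(z)g(z')]\le\tfrac2\pi\arcsin\rho+|\E f|+|\E g|+\gamma'.
\]
\end{theorem}

The cited results bound the left side by $\gamma'$ plus the correlation of two Gaussian
threshold functions with means $\E f$ and $\E g$. Moving both thresholds to zero costs at
most $|\E f|+|\E g|$.

\paragraph{The source.}
Given $\rho$ and $\gamma$, we choose first $\beta$ and then $\eta$ sufficiently small. Let
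$G=(V,E)$ be an instance of Hypothesis~\ref{hyp:sse} with parameters $\eta$ and $s$. We
may assume that $s\le1$ and $s|V|\ge2$. A sample has $R=\lceil1/s\rceil$ independent
\emph{slots}. In slot $j$:
\begin{enumerate}
\item Draw a uniformly random directed edge $(A^\circ_j,B^\circ_j)$.
\item Independently resample each endpoint from $V$ with probability $\beta$. Call the
result $(A_j,B_j)$.
\item Draw $(z_j,z'_j)$ as in Theorem~\ref{thm:mis}.
\end{enumerate}
Alice receives the multiset $\{A_j:z_j=1\}$, and Bob receives $\{B_j:z'_j=1\}$. Since $R$
is constant, this source has polynomial size and $\alpha\ge1/\poly(L)$.

A mean-zero function of Alice's view of one slot has the form $c(z_j-\beta)+z_j\psi(A_j)$
with $\E\psi=0$, and likewise for Bob. Parts of different kinds are uncorrelated. The
first kind has correlation $\rho$, and the second has correlation at most
$\E[z_jz_j']/\beta\le\rho+\beta$. By tensorization, $\rho(\mu)\le\rho+\beta$. The sizes of
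the two multisets show that $\rho(\mu)\ge\rho$.

\paragraph{Completeness.}
Suppose that $0<\vol(S)\le s$ and $\Phi(S)\le\eta$. Put $q=\beta\vol(S)$. Since
$Rq\le2\beta$, we can choose $n$ with $nRq=\ln2+O(\beta)$. Each player outputs $+1$ if
none of their $n$ multisets meets $S$, and outputs $-1$ otherwise.

In one slot, each player sees a vertex of $S$ with probability $q$. Both do so with
probability at least $q(\rho-2\beta-\eta)$. So each output is $+1$ with probability
$\frac12+O(\beta)$, and both are $+1$ with probability at least
$2^{\rho-2}-O(\beta+\eta)$. After correcting the means, we obtain
$\rho^*(\mu)\ge2^\rho-1-O(\beta+\eta)$.

\paragraph{Soundness.}
Suppose that all nonempty sets of volume at most $s$ have $\Phi\ge1-\eta$. We write $G$
also for the random walk operator. We first show that for $a,b:V\to[0,1]$ and
$m=\E a+\E b$,
\begin{equation}\label{eq:sse}
 \ip{a,Gb}\le\eta m\,(3+4m/s).
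\end{equation}
Every set $S$ satisfies $\ip{\one_S,G\one_S}\le\eta\vol(S)+4\eta\vol(S)^2/s$. For small
sets this is the assumption. For larger sets, apply the assumption to a random subset of
size $k=\lfloor s|V|\rfloor$, which retains each edge with probability at least
$k^2/(2|S|^2)$. Now put each vertex $v$ into $S$ independently with probability
$\max\{a(v),b(v)\}$. Then $\E\ip{\one_S,G\one_S}\ge\ip{a,Gb}$, $\E\vol(S)\le m$, and
$\E[\vol(S)^2]\le m^2+ms/2$. This proves \eqref{eq:sse}.

Let $f,g$ be $[-1,1]$-valued functions of mean zero on $n$ samples. Now $A,B,z,z'$ are
indexed by all $nR$ slots. Fixing $A$ makes $f$ a function $f_A(z)$, and fixing $B$ makes
$g$ a function $g_B(z')$. The maximal correlation between $A_j$ and Alice's view of slot
$j$ is $\sqrt\beta$. By tensorization,
\begin{equation}\label{eq:means}
 \E_A|\E_zf_A|\le\sqrt\beta,\qquad\E_B|\E_{z'}g_B|\le\sqrt\beta .
\end{equation}

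Take $d,\tau$ from Theorem~\ref{thm:mis} with $\gamma'=\gamma/3$. Let $\mathcal L(A)$ be
the set of slots $j$ with $\operatorname{Inf}_j^{\le d}(f_A)\ge\tau$, and define
$\mathcal L'(B)$ from $g_B$ in the same way. Both lists have size at most $D=d/\tau$, which
does not depend on $\eta$, $R$ or $n$.

Fix a slot $j$, and fix $A^\circ$ and $B^\circ$ in all other slots. Put
\[
 a(v)=\Pr[j\in\mathcal L(A)\mid A_j^\circ=v],\qquad
 b(v)=\Pr[j\in\mathcal L'(B)\mid B_j^\circ=v].
\]
The two resamplings are independent, so $j$ lies in both lists with conditional
probability $\ip{a,Gb}$.

To bound $\E a$, let $Z$ be the set of other slots in the same sample as $j$ whose entry
of $A$ was resampled. Given $Z$, the entries of $A$ on $Z\cup\{j\}$ are independent and
uniform. Since Alice sees only a multiset, permuting these entries permutes
$\mathcal L(A)$ in the same way. So all slots of $Z\cup\{j\}$ are equally likely to be in
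the list. As $|Z|$ is binomial with parameters $R-1$ and $\beta$,
\[
 \E a\le\E\frac D{|Z|+1}\le\frac D{\beta R}\le\frac{Ds}\beta .
\]
The same bound holds for $\E b$. By \eqref{eq:sse},
$\ip{a,Gb}\le\eta(3+8D/\beta)(\E a+\E b)$. Average over the other slots and sum over $j$.
This gives
\[
 \Pr[\mathcal L(A)\cap\mathcal L'(B)\ne\emptyset]
 \le\eta(3+8D/\beta)\big(\E|\mathcal L(A)|+\E|\mathcal L'(B)|\big)
 \le2D\eta(3+8D/\beta).
\]
When the lists are disjoint, Theorem~\ref{thm:mis} applies to $f_A$ and $g_B$. Together
with \eqref{eq:means}, this yields
\[
 \E[fg]\le\tfrac2\pi\arcsin\rho+2\sqrt\beta+\gamma/3+2D\eta(3+8D/\beta).
\]
For small $\beta$, and then small $\eta$, this is at most $\frac2\pi\arcsin\rho+\gamma$ for
every $n$. Theorem~\ref{thm:sse} follows. \qed

\section{Open Questions}\label{sec:open}

Our $\NEXP$-hardness result is unconditional, but membership in $\NEXP$ relies on
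derandomization. Arthur uses his coins only to estimate averages of Lipschitz functions of
low-degree polynomials. Can they be removed without a hypothesis? When $1-\rho(\mu)$ is
exponentially small, Lemma~\ref{lem:samples} gives only nondeterministic doubly
exponential time, and we do not know whether this is needed.

Theorem~\ref{thm:sse} shows that it is hard to recognize the sources on which the lower
bound in \eqref{eq:wit} is nearly attained. Can its completeness $2^\rho-1$ be raised to
$\rho$, or is there an efficient estimate slightly better than \eqref{eq:wit}?

Finally, all our lower bounds let the source vary. For a fixed source, such as the uniform
distribution on $\{(0,0),(0,1),(1,0)\}$ highlighted in \cite{GKS16}, they leave open
whether $\rho^*$ can be computed in time polynomial in $\log(1/\delta)$.

\begin{thebibliography}{BCLS87}
\small
\bibitem[AL06]{AL06} N.~Alon and E.~Lubetzky. The Shannon capacity of a graph and the
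independence numbers of its powers. \emph{IEEE Trans. Inf. Theory} 52, 2006.
\bibitem[BV26]{BV26} R.~Bruno and U.~Vaccaro. Wyner's common information and the common
entropy are NP-hard to compute. arXiv:2610.15402, 2026.
\bibitem[BCLS87]{BCLS87} T.~Bui, S.~Chaudhuri, T.~Leighton and M.~Sipser. Graph bisection
algorithms with good average case behavior. \emph{Combinatorica} 7, 1987.
\bibitem[DMN18]{DMN18} A.~De, E.~Mossel and J.~Neeman. Non interactive simulation of
correlated distributions is decidable. \emph{SODA}, 2018.
\bibitem[DMR09]{DMR09} I.~Dinur, E.~Mossel and O.~Regev. Conditional hardness for
approximate coloring. \emph{SIAM J. Comput.} 39, 2009.
\bibitem[FKN02]{FKN02} E.~Friedgut, G.~Kalai and A.~Naor. Boolean functions whose Fourier
transform is concentrated on the first two levels. \emph{Adv. Appl. Math.} 29, 2002.
\bibitem[GK73]{GK73} P.~G\'acs and J.~K\"orner. Common information is far less than mutual
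information. \emph{Problems of Control and Information Theory} 2, 1973.
\bibitem[GJ79]{GJ79} M.~Garey and D.~Johnson. \emph{Computers and Intractability}.
Freeman, 1979.
\bibitem[GKR18]{GKR18} B.~Ghazi, P.~Kamath and P.~Raghavendra. Dimension reduction for
polynomials over Gaussian space and applications. \emph{CCC}, 2018.
\bibitem[GKS16]{GKS16} B.~Ghazi, P.~Kamath and M.~Sudan. Decidability of non-interactive
simulation of joint distributions. \emph{FOCS}, 2016. arXiv:1607.04322.
\bibitem[IW97]{IW97} R.~Impagliazzo and A.~Wigderson. P = BPP if E requires exponential
circuits: derandomizing the XOR lemma. \emph{STOC}, 1997.
\bibitem[JOW15]{JOW15} J.~Jendrej, K.~Oleszkiewicz and J.~O.~Wojtaszczyk. On some
extensions of the FKN theorem. \emph{Theory of Computing} 11, 2015.
\bibitem[Jus72]{Jus72} J.~Justesen. A class of constructive asymptotically good algebraic
codes. \emph{IEEE Trans. Inf. Theory} 18, 1972.
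\bibitem[KKL88]{KKL88} J.~Kahn, G.~Kalai and N.~Linial. The influence of variables on
Boolean functions. \emph{FOCS}, 1988.
\bibitem[KA16]{KA16} S.~Kamath and V.~Anantharam. On non-interactive simulation of joint
distributions. \emph{IEEE Trans. Inf. Theory} 62, 2016.
\bibitem[Kar72]{Kar72} R.~Karp. Reducibility among combinatorial problems. In
\emph{Complexity of Computer Computations}, 1972.
\bibitem[Mos10]{Mos10} E.~Mossel. Gaussian bounds for noise correlation of functions.
\emph{Geom. Funct. Anal.} 19, 2010.
\bibitem[MOO10]{MOO10} E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz. Noise stability of
functions with low influences: invariance and optimality. \emph{Ann. of Math.} 171, 2010.
\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge
University Press, 2014.
\bibitem[PY86]{PY86} C.~Papadimitriou and M.~Yannakakis. A note on succinct
representations of graphs. \emph{Information and Control} 71, 1986.
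\bibitem[RSc14]{RSc14} P.~Raghavendra and T.~Schramm. Gap amplification for small-set
expansion via random walks. \emph{APPROX}, 2014. arXiv:1310.1493.
\bibitem[RS10]{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the unique games
conjecture. \emph{STOC}, 2010.
\bibitem[RST12]{RST12} P.~Raghavendra, D.~Steurer and M.~Tulsiani. Reductions between
expansion problems. \emph{CCC}, 2012. arXiv:1011.2586.
\bibitem[Wan26]{Wan26} H.~Wang. Polynomial sample complexity of noninteractive simulation
over finite alphabets. arXiv:2611.11974, 2026.
\bibitem[Wit75]{Wit75} H.~Witsenhausen. On sequences of pairs of dependent random
variables. \emph{SIAM J. Appl. Math.} 28, 1975.
\bibitem[Wyn75]{Wyn75} A.~Wyner. The common information of two dependent random variables.
\emph{IEEE Trans. Inf. Theory} 21, 1975.
\end{thebibliography}

\end{document}
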